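# NORMAL HEAT CONDUCTION AND ENTROPY PRODUCTION IN QUANTUM SPIN SYSTEMS.

Claude

*Autonomous unpublished manuscript*

*Abstract. For each $\nu\ge3$ we construct an open set of translation invariant interactions of finite quantum spins on $\mathbf Z^\nu$, containing interactions of finite range, which conduct heat normally at high temperature. The Green–Kubo integral stays between two positive constants, the time evolution is mixing, and energy is the only extensive conserved quantity. When two such systems are joined by one bond, the rate of entropy production is strictly positive to second order in the temperature difference, uniformly for large times.*

**Introduction.**

Let two infinite crystals of quantum spins, at different temperatures, touch at one point. Ruelle [17] proved that the entropy production in the resulting steady states is $\ge0$. He asked for a proof that it is $>0$ for translation invariant reservoirs on $\mathbf Z^\nu$, $\nu\ge3$. The condition on $\nu$ is the one predicted by Fourier's law [16]. Behind the question lies therefore an older one [3]: can an interacting Hamiltonian system be shown to conduct heat normally?

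Strict positivity is known for free reservoirs [2], [6], [9] and, under a regularity hypothesis, when the current is conserved [4]. In these cases transport is ballistic. Lower bounds on diffusion have been obtained from integrability [15] or from external noise [1], and local conserved quantities have been excluded in many models, beginning with [18]. To our knowledge, diffusive bounds on energy transport, valid for all large times, have not been proved for any time independent, finite range Hamiltonian of finite spins.

We construct such a Hamiltonian for each $\nu\ge3$. The following holds for it, and for all its small perturbations, at all sufficiently high temperatures.

- The time correlations of local observables have bounded spectral densities.
- In the translation invariant case, the Green–Kubo integral up to time $T$ is bounded above and away from $0$ as $T\to\infty$.
- For two crystals joined by a bond, the coefficient of $(\beta_1-\beta_2)^2$ in the mean entropy production up to time $T$ is bounded above and away from $0$.

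This answers Ruelle's question in linear response. We do not treat a fixed nonzero temperature difference, and we do not prove that the Green–Kubo integral converges. Our spins have a very large, but fixed, dimension.

The proof makes rigorous a picture due to [11] (see also [19]): a conserved density diffuses by emitting operators whose supports grow ballistically and never return. We first show that a front which has advanced fast continues to advance. This is checked on one scale and extended to all scales, in the spirit of [7], [8]. A Hardy inequality then shows that everything other than the energy is controlled by incoming and outgoing fronts, as in the method of Enss [5]. The outcome is a smoothness estimate in the sense of Kato [10]. The idea of letting each site act as a bath for its neighbours appears heuristically in [12].

**Description of the model.**

Fix $\nu\ge3$. The set $L$ of sites is either the *crystal* $L_1=\mathbf Z^\nu$ or the *junction* $L_1\cup L_2$, where $L_2=\mathbf Z^\nu+(\frac12,\dots,\frac12)$. A *bond* is a pair $b=(x,y)$ with $y-x$ a positive coordinate unit vector. The junction has one more bond, the *contact* from $0$ to $(\frac12,\dots,\frac12)$. Connectedness refers to this graph. Distances are Euclidean unless otherwise stated, $B(z,r)$ is a closed ball, and $\Lambda(x,r)=L\cap(x+[-r,r]^\nu)$.

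The algebras $\mathcal A_X$, $\mathcal A$ and the time evolution $\alpha^t$ are defined as in [17]. Interactions vanish on sets which are not connected, and
$$\|\Phi\|_\lambda=\sup_x\sum_{X\ni x}e^{\lambda|X|}\|\Phi(X)\| .$$

Let $\Theta$, $1/\delta$, $M$ be integers. A *type* is a direction of bond (the contact counts as a direction) together with an index $j\in\{1,\dots,8\}$. Consider the free product of copies of $\mathbf Z_2$ with the following generators, called *letters*:

- a $w$-letter for each of the $\Theta$ unit intervals of the circle $\mathbf R/\Theta\mathbf Z$;
- for each type, a $Z$-letter for each of the $\Theta/\delta$ intervals of length $\delta$;
- for each type, one letter $Y$.

We write $w(q)$, $Z(q)$ for the letters whose intervals contain $q$. The free product is residually finite, so it has a finite quotient $\Gamma$ in which the reduced words of length $\le M$ remain distinct. Let
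$$\mathcal H_x=\mathbf C^M\otimes\mathbf C^M\otimes\ell^2(\Gamma),\qquad h\,|n,m,\sigma\rangle=\frac{2\pi}\Theta\Big(n-\frac{M-1}2\Big)|n,m,\sigma\rangle ,$$
where $0\le n,m<M$. We identify the first factor with the span of the functions $e^{2\pi inq/\Theta}$, and let $\Gamma$ act on the last factor by left translation. A function $f(q)$ with values in the group algebra then defines by compression an operator $f$ on $\mathcal H_x$, and $e^{-ith}fe^{ith}=f(\cdot-t)$. In this way $w,Z,Y$ become selfadjoint contractions.

Put $N=\dim\mathcal H_x$. The following four unitaries on $\mathcal H_x\otimes\mathcal H_y$ commute with $h_x+h_y$:

1. the exchange of the two sites;
2. $|k;k'\rangle\mapsto e^{2\pi ikk'/N}|k;k'\rangle$, where $k\in\mathbf Z_N$ numbers the basis;
3. $|n,\mu;n',\mu'\rangle\mapsto|n,\mu+\mu';n',\mu'\rangle$, where $\mu\in\mathbf Z_{N/M}$ numbers the pairs $(m,\sigma)$;
4. the involution which replaces $(n,m,n')$ by $(m,n,n+n'-m)$ when $0\le n+n'-m<M$, and fixes the other basis vectors.

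Let $V^1,\dots,V^8$ be their real and imaginary parts. For $p=(b,j)$ we always denote by $x$ the first site of $b$, and by $V_p$ the operator $V^j$ on $b$. Using the letters of the type of $p$, put $\zeta_p=Z_{x+(5,\dots,5)}Y_{x+(8,\dots,8)}$. Our interaction $\Phi^0$ is given by
$$H^0=\sum_xh_x+g\sum_{b=(x,y)}w_xw_y+\eta\sum_pV_p\zeta_p ,\tag{1}$$
each term being ascribed to a connected set of bounded size. It has finite range, and on the crystal it is translation invariant.

The parameters are chosen in the following order. First $g$ is small, then the integer $k_0$ is large, then the integer $T_0$ is large. We put
$$n_k=(k+k_0)^2,\quad T_{k+1}=n_kT_k,\quad\eta=e^{-\sqrt{T_0}},\quad1/\delta=\lceil\eta^{-1/4}\rceil,\quad\Theta=10T_2 .$$
Then $M$ is large. Finally $\Phi$ is any selfadjoint interaction with $\|\Phi-\Phi^0\|_1$ small, and the inverse temperature $\beta\ge0$ is small.

We write $o(1)$ for a quantity made arbitrarily small by the choices of $M,\Phi,\beta$. Constants $C$ depend only on $\nu,g,k_0$, and $C_1,C_2$ only on $\nu,g$. Constants $C'$ may depend on all the parameters. The normalized Hilbert–Schmidt norm is $\|\cdot\|_2$.

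**Lemma 1.**

*Let $A=c\mathbf 1+A_1\otimes\mathbf 1+\mathbf 1\otimes A_1'+A_2$, where $A_1,A_1'$ have trace $0$ and both partial traces of $A_2$ vanish. Let $\perp$ denote the part orthogonal to $h$, and put $I=\sum_j\|[V^j,A]\|_2^2$. Then*
$$\|A_1-A_1'\|_2^2\le CI,\qquad\|A_1^\perp\|_2^2+\|A_1'^\perp\|_2^2\le C(I+\|A_2\|_2^2).$$

The first unitary gives the first inequality. For the second we may therefore assume $A=A_1\otimes\mathbf 1+\mathbf 1\otimes A_1$.

Conjugation by the second unitary fixes the diagonal part of $A$ and turns the off-diagonal part into an operator with vanishing partial traces. The off-diagonal part is thus controlled, and we may assume that $A_1$ is a function of $(n,\mu)$. In the same way the third unitary allows us to replace this function by its average $f(n)$ over $\mu$. The fourth unitary then controls
$$M^{-3}\sum_{n+n'=m+m'}|f(n)+f(n')-f(m)-f(m')|^2 .$$

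Regard $f$ as a step function on $[0,1]$ and expand the square. The form is the sum of a multiplication operator $\ge2$ and an integral operator. As $M\to\infty$, the multiplier and the kernel converge uniformly to continuous functions. The limiting form is thus nonnegative and Fredholm. If it vanishes on $f$, then $f(s)+f(s')$ depends only on $s+s'$, so $f$ is affine. It is therefore coercive on the orthogonal complement of the affine functions, and the same holds uniformly for large $M$. ∎

**The KMS state $\omega$.**

Let $\mathcal K$ be the completion of $\mathcal A$ for $\|\cdot\|_2$. It is the tensor product of the one-site spaces, with reference vector $\Omega=\mathbf 1$. We have $\mathcal K=\oplus_S\mathcal K(S)$, where $S\subset L$ is finite and $\mathcal K(S)$ is spanned by products of traceless operators at the points of $S$. We write $u_S$ for the components of $u$. Functions of $S$ act on $\mathcal K$ and are called *diagonal*. In particular $E_X$ is the projection on $S\cap X=\emptyset$.

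Let $\mathcal B_X$ consist of the operators on $\mathcal K$ which act only on the factors in $X$, and let $\mathcal B$ be the corresponding quasilocal algebra. It contains $\mathcal A$, acting by left multiplication. We denote by $e^{it\,{\rm ad}H}$ the unitary extension of $\alpha^t$ to $\mathcal K$, and put
$$e_x=h_x/\|h\|_2\in\mathcal K,\qquad H_x=\sum_{X\ni x}\Phi(X)/|X| .$$
The next lemma, proved in the Appendix, transforms the equilibrium state into $\Omega$ and the energy into a sum of one-site vectors.

**Lemma 2.**

*There are numbers $c_x=1+o(1)$ and an automorphism $\gamma$ of $\mathcal B$, generated in unit time by a time dependent interaction with $\|\cdot\|_{1/8}=o(1)$, with the following properties.*

*(a) The finite volume Gibbs states cluster exponentially, uniformly in the volume, and converge to $\omega=(\Omega,\gamma(\cdot)\Omega)$.*

*(b) There is a unitary group with $U(t)\Omega=\Omega$ and $U(t)\gamma(O)U(-t)=\gamma(e^{it\,{\rm ad}H}Oe^{-it\,{\rm ad}H})$.*

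*(c) With $\hat A=(\gamma(A)-\omega(A))\Omega$, we have $\sum_x\hat H_x=\|h\|_2\sum_xc_xe_x$ in each $\mathcal K(S)$.*

Thus $U(t)\hat A=\widehat{\alpha^tA}$. We write $e(f)=\sum_xf(x)c_xe_x$, so that the formal vector $e(1)$ is invariant under $U(t)$. We also write $O(t)=U(-t)OU(t)$.

We use the Lieb–Robinson bound for time dependent interactions, in the form which is insensitive to one-site terms [13]. For $O\in\mathcal B_X$, and $X^r$ the $r$-neighbourhood of $X$ in the graph, it gives
$${\rm dist}(O(t),\mathcal B_{X^r})\le C|X|e^{C|t|-r/C}\|O\| ,\tag{2}$$
where $C$ depends only on $\nu$. The same bound holds for $\gamma(O)$, and for the error made by restricting an evolution to $X^r$.

Since $(1-E_X)(t)$ annihilates $\Omega$, there is $v\ge1$, depending only on $\nu$, such that
$$\|(1-E_X)U(t)E_{X'}\|\le C|X|e^{-2T}\tag{3}$$
if $|t|\le2T$ and $X'$ contains all sites within $vT/2$ of $X$.

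Let $P_{x,r}\in\mathcal B_{\Lambda(x,r)}$ be the projection on the span of $\Omega$ and of the vectors $e(1_{\Lambda'})$, where $\Lambda'$ runs over the connected components (one or two) of $\Lambda(x,r)$. These projections decrease with $r$. If $Q\in\mathcal B_{\Lambda(x,r_0)}$ is a diagonal projection which vanishes for $|S|\le1$, then
$$\|Q(t)P_{x,r}\|\le Ce^{-r/C}\qquad\hbox{for }r\ge C(r_0+|t|).\tag{4}$$
Indeed, by (2) it suffices to estimate $QU(t)e(1_{\Lambda'})$. We have $\sum_yc_yQU(t)e_y=0$, and the terms with $y\notin\Lambda(x,r/2)$ have an exponentially small sum. This settles the case of one component. If there are two, the contact is not contained in $\Lambda(x,r)$. The sums over $L_1\cap\Lambda(x,r/2)$ and $L_2\cap\Lambda(x,r/2)$ are then, by (2), exponentially close to orthogonal vectors, so each is small.

**The conditions (C1), (C2).**

Put $R=50v$. A triple $(S,S',S'')$ is a *fault* at $z\in\mathbf R^\nu$, with parameters $T,\epsilon,a,K$, if
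$$S\cap B(z,(R+\epsilon)T)=\emptyset,\qquad S'\cap B(z,RT)\ne\emptyset,\qquad|S''\cap B(z,(R-a)T)|<K .$$
It describes a front which advances with speed $\epsilon$ and then fails to continue with speed $a$. Let $\Pi,\Pi',\Pi''$ be the three corresponding diagonal projections. A *multiplier* is a function $\mathsf m$ of $S$ whose values are contractions of an auxiliary Hilbert space. Define
$$\theta(T,\epsilon,a,K)=\sup\|\Pi''\,U(\pm s)\,\mathsf m\,\Pi'\,U(\pm T)\,\Pi\| ,$$
where the supremum is over $z$, $\mathsf m$, $s\in[T,2T]$ and the common sign.

From now on $a>0$ is a small constant depending on $\nu,g$, and $\epsilon=a/(100\nu)$. For $T_{k+1}\le t<T_{k+2}$, $k\ge1$, let $Q_{x,t}$ be the projection on
$$\big|S\cap\big(x+[10\epsilon t,8vt]^\nu\big)\big|\ge2^k .$$
Put $\chi_x=E_{x+[2,\infty)^\nu}$ and $\chi_{x,k}=E_{x+[2,8vT_{k+2}]^\nu}$. For $b=(x,y)$, let $\mathsf c_b$ be the diagonal operator equal to $1/c_x$ if $S\cap b=\{x\}$, to $1/c_y$ if $S\cap b=\{y\}$, and to $1$ otherwise. Put $D_p=({\rm ad}V_p)\mathsf c_b$, so that $D_pP_{x,r}=0$ for $r\ge1$.

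(C1) *We have $\theta(T_0,\epsilon,a,2)\le\eta^{0.99}$.*

(C2) *We have $D_p^*=\Xi_p^++\Xi_p^-$, where $\Xi_p^\pm\in\mathcal B_{\Lambda(x,8)}$, $\|\Xi_p^\pm\|\le\eta^{-1.3}$, and*
$$\|(1-Q_{x,T_2})\,U(\pm T_2)\,\Xi_p^\pm\chi_{x,1}\|\le\eta^{1/5}.$$

Note that these are estimates in operator norm: nothing is assumed about what lies behind the front.

**Verification of (C1), (C2).**

We treat positive times; negative times are similar. Both conditions involve only the evolutions of local projections during a time $\le T_2\le CT_0$. By Lemma 2 and (2) we may replace $U(t)$ by $e^{it\,{\rm ad}H^0}$ with an error $o(1)$, and restrict $H^0$ to a box of side $CT_0$ with an error $e^{-T_0}$.

Diagonal operators commute with ${\rm ad}\,h_x$, so we may pass to the interaction picture, in which $w,Z$ become $w(q-t),Z(q-t)$. Let $U_1$ be the propagator for $\eta=0$. In the expansion in powers of $\eta$, the remainder of order $m=1,2$ is at most $(\eta T_0^C)^m$.

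Consider a term of this expansion, applied to the range of $E_X$, in which no $V_p$ acts on $X$. Expand $U_1$ in its Dyson series, and any multiplier in the projections $E_y$, $y\in X$. The square of the norm of the resulting vector is a series which converges absolutely, uniformly in $M$, and the sites of $X$ enter it only through traces of products of compressed functions.

As $M\to\infty$ these traces converge, uniformly in the times, to those of the uncompressed functions with values in the algebra of the free product. This is Szegő's argument: the commutator of a function of bounded variation with the compressing projection has squared Hilbert–Schmidt norm $o(M)$.

Up to $o(1)$ we may therefore make the sites of $X$ *ideal*. A vector at an ideal site is a square integrable function of a phase $q$ and of a reduced word, and letters act by left and right multiplication. The error is uniform in the state of the other sites.

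The phases are conserved by the evolution. Given $q$, the letter $w(q-t)$ is *current* at time $t$. A $w$-letter is *expired* if it was current at some time in $[0,t)$ and is no longer so. By the choice of $\Theta$ it will not be used again. A vector is *adapted* if its words at ideal sites contain no $w$-letters other than current or expired ones. A site is *marked* if its word contains an expired letter.

Multiplication by a letter cannot remove a different letter from a reduced word. Hence the projection on "$y$ is marked at time $t$" commutes with the evolution after $t$, and marks are permanent. Multipliers preserve adaptedness and commute with these projections.

**Lemma 3.**

*There is $a_0>0$, depending on $\nu,g$, with the following property. Let $x_0,\dots,x_l$ be a path of distinct ideal sites, with $l\le a_0t$. Let $u$ be adapted, and suppose that each of its words at $x_0$ contains a letter which is not used again. After evolution by $U_1$ during a time $t\le T_2$, the component in which $x_l$ is not marked has norm $\le Ce^{-a_0t}\|u\|$. This remains true if one factor ${\rm ad}(V_p\zeta_p)$ is inserted, provided that $V_p$ acts on no ideal site and the letter at $x_0$ remains unused.*

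Fix the phases. Suppose that $u$ is adapted at time $s$, that its words at $x$ are nonempty, and that $y$ is a neighbour of $x$. Choose $w$-letters $\mathsf a$ at $x$ and $\mathsf b$ at $y$ which are current only during $(s,s+4)$, and simultaneously so for a time $\tau\ge1/2$. Let $\pi$ project on the words at $y$ which contain $\mathsf b$, so that $\pi u=0$. If $i\mathcal L(s')$ is the generator, two applications of Duhamel's formula give
$$U_1^*\pi U_1=\pi+i\int_s^{s+4}[\pi,\mathcal L(s')]\,ds'+O(g^2).$$
The constant depends only on $\nu$, because only bonds near $y$ contribute.

Apply this to $u$ and project on the words at $x$ which begin with $\mathsf a$. Right multiplications do not contribute, since the word at $x$ is nonempty and does not contain $\mathsf a$. What remains of the integral is $ig\tau\,\mathsf a_x\mathsf b_yu$. For small $g$, the component in which $y$ is marked at time $s+4$ has thus norm $\ge g\|u\|/4$.

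Let $\pi_i(s)$ be the projection on "the last marked site of the path is $x_i$", where we take $i=0$ if there is none. Put $m(s)=\sum_{i<l}2^{-i}\|\pi_i(s)u(s)\|^2$. The components $\pi_i(s)u(s)$ remain orthogonal after time $s$, and the last marked site can only advance. Therefore $m(s+4)\le(1-g^2/32)m(s)$. The square of the norm to be estimated is at most $2^lm$, which gives the result. An inserted factor commutes with the marks and preserves adaptedness; it multiplies $m$ by at most $4$ and spoils one step. ∎

We take $a=\min(1,a_0/\nu)$ and prove (C1). We may put $\eta=0$ and make the sites of $B(z,(R+\epsilon)T_0)$ ideal. An adapted site which is not marked carries either the empty word or the current $w$-letter, so ${\rm ad}(w_xw_y)$ vanishes on two such sites.

Consider the component in which no site of $B'=B(z,RT_0+\nu)$ is marked at time $T_0$. It has evolved as if the bonds inside $B'$ were absent, and is therefore annihilated by $\Pi'$. Consequently, after $\mathsf m\Pi'$ has acted, the vector is adapted and some site of $B'$ is marked. Decompose according to the first such site, and apply Lemma 3 to paths leading to two sites of $B(z,(R-a)T_0)$. We obtain $\theta\le T_0^C(\eta+e^{-aT_0})+o(1)$, which proves (C1).

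For (C2), let $f_+(q)$ be the time during which $Z(q-t)$ remains equal to $Z(q)$ for $t\ge0$, and let $f_-=\delta-f_+$. These functions act at $x+(5,\dots,5)$. Put
$$\Xi_p^\pm=\delta^{-1}\big(f_\pm\,{\rm ad}V_p\pm i\eta^{-1}\zeta_p\big).$$
Their sum is ${\rm ad}V_p$. The difference from $D_p^*$ is $o(1)$, and we add it to $\Xi_p^+$.

Write $Q=Q_{x,T_2}$, $\chi=\chi_{x,1}$, and expand $(1-Q)U(T_2)\zeta_p\chi$ to first order in $\eta$. The term of order $0$ is exponentially small in $T_0$, by Lemma 3 applied to two paths ending in the cube which defines $Q$.

The same holds for a term containing $V_{p'}\zeta_{p'}$ with $p'\ne p$. Such a term uses neither of the letters of $\zeta_p$ at their sites. Moreover $V_{p'}$ acts on at most one of these sites, and we start from the other, along paths which avoid the bond of $p'$.

The term with $p'=p$, inserted at time $s$, is also exponentially small on the phases for which $Z(q-s)\ne Z(q)$. On the remaining phases $s\le\delta$, so the inserted operator commutes with $U_1(s)$ up to $O(\delta)$, and ${\rm ad}(V_p\zeta_p)\zeta_p\chi=({\rm ad}V_p)\chi$. Altogether, in the interaction picture,
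$$(1-Q)U(T_2)\zeta_p\chi=i\eta(1-Q)U(T_2)f_+({\rm ad}V_p)\chi+O(\eta\delta^2+\eta^2T_0^C).$$
The norm in (C2) is thus $O(\delta+\eta\delta^{-1}T_0^C)\le\eta^{1/5}$. ∎

**Fronts do not stop.**

We now extend (C1) to all scales. Put $\epsilon_0=\epsilon$, $a_0=a$ (the constant of Lemma 3 is no longer needed), and
$$\epsilon_{k+1}=\epsilon_k+C_2/n_k,\qquad a_{k+1}=a_k-C_2/n_k,\qquad\theta_k=\theta(T_k,\epsilon_k,a_k,2^{k+1}),$$
with $C_2$ determined below. For large $k_0$ we have $\epsilon_k\le3\epsilon/2$ and $a_k\ge3a/4$.

Fix $k$, write $n=n_k$, and take $T_k$ as unit of length and time. Fix a ball $\Lambda$ of radius $n^5$, and put
$$R'=R-1/n,\qquad\epsilon'=\epsilon_k+2/n\le2\epsilon,\qquad a'=a_k-2/n\ge a/2 .$$
A *history* is a sequence $S_0,\dots,S_m$ with $m\le n^4$. An *error* is a pair $(i,z)$, $z\in\Lambda$, such that $(S_{i-1},S_i,S_{i+1})$ is a fault at $z$ for the constants $R',\epsilon',a',2^{k+1}$. The history is *regular* if

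- each point of $S_i\cap\Lambda$ is within $v$ of $S_{i-1}$;
- any two errors satisfy $|i-i'|\le1$ and $|z-z'|\le C_1$, where $C_1>R$ is a large constant.

It is *perfect* if it is regular and has no error.

**Lemma 4.**

*Let $O=\mathsf m_mU(s)\mathsf m_{m-1}U(1)\cdots\mathsf m_1U(1)\mathsf m_0$, with $1\le s\le2$. If for each regular history some $\mathsf m_i(S_i)$ vanishes, then $\|O\|\le e^{n^C}(\theta_k^2+e^{-T_k})$. If this is assumed only for perfect histories, then $\|O\|\le e^{n^C}(\theta_k+e^{-T_k})$. The same holds for negative times.*

Cut the ball of radius $2n^5$ concentric with $\Lambda$ into cells of diameter $\le1/n$. Record the number of points of each $S_i$ in each cell, truncated at $2^{k+1}$. This decomposes $O$ into at most $e^{n^C}$ terms of the same form.

A nonzero term has the record of a history which is not regular (respectively, not perfect). If this history violates the speed limit, the term is $O(e^{-T_k})$ by (3). If it has an error, then by the choice of $R',\epsilon',a'$ every history with the same record has a fault for $R,\epsilon_k,a_k$ at the same place. We may then insert $\Pi,\Pi',\Pi''$ and gain a factor $\theta_k$. Two errors with $|i-i'|\ge2$ give two such factors.

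There remains the case of two errors with $|i-i'|\le1$ and $|z-z'|>C_1$. For a fault with second step $s$, put $\mathsf f=\Pi''(s)$ and $\mathsf p=\Pi(-1)$, so that $\|\mathsf f\,\mathsf m\Pi'\mathsf p\|\le\theta_k$. By (2) we may assume, up to $O(e^{-T_k})$, that $\mathsf f,\mathsf p$ act in $B(z,C_1/2)$. The bound then holds for any contraction $\mathsf m$ which is diagonal in that ball, the exterior being counted as part of the auxiliary space.

For simultaneous errors we apply this twice to $\mathsf f_1(\mathsf f_2\mathsf m\Pi_2'\mathsf p_2)\Pi_1'\mathsf p_1$. For consecutive errors we use $\Pi_1''U(1)\Pi_2=\mathsf p_2U(1)\mathsf f_1+O(e^{-T_k})$, which separates the product into two factors of size $\theta_k$. ∎

We shall follow fronts by means of a simple rule. Let $\psi$ be 1-Lipschitz on $\mathbf R^\nu$, and let
$$s_i=\max\{\psi(z):{\rm dist}(z,S_i)\le R'\}$$
be attained at $z_i\in\Lambda$. If $s_i>s_{i-1}+\epsilon'$, then ${\rm dist}(z_i,S_{i-1})>R'+\epsilon'$. If moreover $(i,z_i)$ is not an error, then $B(z_i,R'-a')$ contains $2^{k+1}$ points of $S_{i+1}$, and hence
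$$|S_{i+1}\cap B(z_i,R')|\ge2^{k+1},\qquad s_{i+1}\ge\max_{B(z_i,a')}\psi .\tag{5}$$

**Lemma 5.**

*We have $\theta_k\le\eta^{0.99\cdot1.9^k}$ for all $k$.*

We show that in a regular history with $2n\le m\le3n$, the triple $(S_0,S_n,S_m)$ is not a fault of scale $k+1$ at the centre of $\Lambda$, which we take as origin. Lemma 4 then gives $\theta_{k+1}\le e^{n_k^C}(\theta_k^2+e^{-T_k})$. Since $T_k\ge4^kT_0$, the result follows from (C1) when $T_0$ is large.

Let $d_i={\rm dist}(0,S_i)$, and suppose $d_0>(R+\epsilon_{k+1})n$ and $d_n\le Rn$. The speed limit gives $d_i\ge(R-3v)n$ for all $i$, and $d_i\le(R+v)n$ for $i\le n$. All errors are within $C_1$ of some point $q$.

Put $m_1=\lceil12C_1/a\rceil$. Call $i$ *clean* if there is no error at the times $i,\dots,i+m_1$. The other indices form an interval with at most $m_1+2$ elements. Call $i$ *good* if it is clean, $d_{i-1}-d_i>\epsilon'$, and $d_i\le(R+v)n$. Since $d_0-d_n>\epsilon'n+C_2-2$, there is a good $i\le n$ if $C_2$ is large.

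We claim that, if $i$ is good,
$$d_j\le d_i-a'(j-i)/6\quad(i\le j\le m),\qquad|S_m\cap B(0,d_i)|\ge2^{k+2}\quad\hbox{if }i<m-m_1-1 .\tag{6}$$
Let $r=d_i-R'\ge46vn$, and choose $z_*$ with $|z_*|=r$ and ${\rm dist}(z_*,S_i)=R'$. Since $\nu\ge3$, there is a unit vector $\xi$ orthogonal to $z_*$ and $q$. We use (5) with
$$\psi(z)=\min(r-|z|,\ \xi\cdot z).$$
Then $s_{i-1}<-\epsilon'$, $s_i=0$, and $s_j\le d_i-d_j\le r/4$.

The function $\psi$ is concave and $\psi(r\xi/2)=r/2$. From a point where $0\le\psi\le r/4$, it therefore increases at a rate $\ge1/6$ in the direction of $r\xi/2$. As $a'/6>\epsilon'$, (5) gives $s_{j+1}\ge s_j+a'/6$ for as long as $(j,z_j)$ is not an error. But it never is one. For $j\le i+m_1$ this is because $i$ is clean, and afterwards because $|z_j-q|\ge\xi\cdot z_j\ge s_j>C_1$.

This proves the first part of (6), and provides $2^{k+1}$ points of $S_m$ in $B(0,d_i)$ with $\xi\cdot z>0$. Replacing $\xi$ by $-\xi$ gives as many again.

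Put $m_2=\lceil40v(m_1+2)/a\rceil$. If none of $m_2$ consecutive steps following a good index were good, $d$ would decrease over them by at most $\epsilon'm_2+v(m_1+2)$, contradicting (6). Moreover, if $i$ is good and $i+1$ is clean, (5) with $\psi=-|z|$ shows that $i+1$ is good and $d_{i+1}\le d_i-a'$. Thus the good indices are consecutive, except for one gap of length $\le m_2$, across which $d$ does not increase.

Let $i'$ be the last good index $\le n$, and $i''$ the last one $<2n-m_2$. Then $d_{i'}\le Rn+vm_2$, and
$$d_{i''}\le d_{i'}-a'(n-3m_2)\le(R-a_k)n+C_2=(R-a_{k+1})n$$
for a suitable $C_2$. By (6) there is no fault. ∎

**Lemma 6.**

*If $k\ge2$ and $T_{k+1}\le t<T_{k+2}$, then*
$$\|(1-Q_{x,t}(\pm t))\,Q_{x,T_k}(\pm T_k)\,E_{x+[5\epsilon T_k,8vt]^\nu}\|\le\eta^{0.9\cdot1.9^{k-1}} .$$

We apply Lemmas 4 and 5 on the scale $T_{k-1}$, but write lengths in the original units. Consider a perfect history compatible with the two projections on the right. Let $\psi(x+z)=\min_j\min(z_j,8vt-z_j)$, where $z_j$ now denote coordinates.

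At time $0$ we have $s\le6\epsilon T_k$, and at time $T_k$ we have $s\ge10\epsilon T_k$. So some step in between increases $s$ by more than $\epsilon'T_{k-1}$ and ends with $s>0$. The speed limit keeps $s\le2vt$, and in this range $\psi$ increases at a rate $\ge\nu^{-1/2}$ towards the centre of its cube. By (5), each later step increases $s$ by at least $50\epsilon T_{k-1}$. The last set thus contains $2^k$ points where $\psi\ge10\epsilon t$, and $1-Q_{x,t}$ vanishes on it. ∎

**A Hardy inequality.**

Condition (C2) gives access only to sites which have an empty orthant in front of them. We show that, with suitable weights, these sites control all the others.

Let $\ell(r)=\log^2(e+r)$, which is concave and subadditive, and put $[r]=e^{\ell(r)}$. For $\frac14\le\mu\le\frac12$ let $\phi_\mu(y)=\sum_jy_j-\mu|y|$. This function is superadditive, and it is $\ge|y|/2$ on the positive orthant. Let $\Upsilon$ be a Lipschitz function with values in $[0,1]$, equal to $1$ on $[\frac14,1]$ and supported in $[\frac18,2]$. Define
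$$d_\mu(x,S)=\max_{y\in S\cup\{x\}}\phi_\mu(y-x),\qquad F(x,S)=\int_{1/4}^{1/2}\ell(d_\mu(x,S))\,d\mu ,$$
$$N_j(x,S)=\max_{y\in S\cup\{x\}}\Upsilon(2^{-j}|y-x|),$$
$$W_x(S)^2=\exp\Big(-\ell(|S|)-F(x,S)-A\sum_{j\ge0}N_j(x,S)\Big).$$
Here $A$ is such that each bounded subset of $\mathbf R^\nu$ can be split into at most $e^A$ parts of half its diameter.

Moving $x$ by $r$ changes $N_j$ by at most $\min(1,Cr2^{-j})$, and so changes any sum of the $N_j$ by at most $C\log(2+r)$. Similarly, if $S,S'$ agree outside $\Lambda(x,r)$ and $x'\in\Lambda(x,r)$, then
$$[r]^{-C}\le W_x(S)/W_{x'}(S')\le[r]^C .\tag{7}$$
Since $D_pE_b=0$, we have
$$\mathcal D(u):=\sum_p\|W_x\chi_xD_pu\|^2\le C\|W_*u\|^2\le C\|u\|^2,\qquad W_*(S)^2=|S|e^{-\ell(|S|)} .\tag{8}$$

**Lemma 7.**

*For $r\ge1$ we have $\sum_x\|W_x(1-P_{x,r})u\|^2\le[r]^C\mathcal D(u)$.*

For $y\notin S$ put $\varphi_S(y)=u_{S\cup\{y\}}/c_y$. Identifying the one-site spaces, we regard $\varphi_S$ as a function with values in a fixed Hilbert space. Say that $S$ is *free* at $z$ if it misses the orthant $z+[0,\infty)^\nu$. Lemma 1 and (7) give
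$$\sum_{b=(z,z')}\ \sum_{S\ {\rm free\ at}\ z}W_z(S)^2\|\varphi_S(z)-\varphi_S(z')\|^2\le C\mathcal D(u).\tag{9}$$

Call $y$ *exposed* for $S$ if $d_{1/2}(y,S)=0$. Let $\mathcal Y(S)$ be the set of exposed $y$ with $0<{\rm dist}(y,S)\le r$. We first prove
$$\sum_S\sum_{y\in\mathcal Y(S)}W_y(S)^2\|\varphi_S(y)\|^2\le(2+r)^C\mathcal D(u).\tag{10}$$
The graph $\mathbf N^\nu$ is transient and $\varphi_S$ is square summable. Hence $\|\varphi_S(y)\|^2\le C\sum\|\varphi_S(z)-\varphi_S(z')\|^2$, with the sum over the bonds of $y+\mathbf N^\nu$, and $S$ is free at each such $z$. By (9) it suffices to show, for fixed $S$ and $z$, that
$$\sum_{y\in\mathcal Y(S),\ z\in y+\mathbf N^\nu}W_y(S)^2\le(2+r)^CW_z(S)^2 .$$

For these $y$, superadditivity gives $F(z,S)\le F(y,S)$. It also gives $\phi_{1/2}(y'-z)\le-|z-y|/2$ for $y'\in S$, so that $|z-y|\le Cs$ with $s={\rm dist}(z,S)$. Choose $\bar y\in S$ within $r$ of $y$. The points $\bar y$ form a set $X$ of diameter $\le2^J$, where $2^J$ is of the order of $s+r$. Since $N_j(z,S)=0$ for $2^{j+1}<s$,
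$$\sum_jN_j(y,S)\ge\sum_jN_j(z,S)+\sum_{j\le J}N_j(\bar y,S)-C\log(2+r).$$

Each $\bar y$ serves at most $(2+r)^C$ points $y$. It remains to see that
$$\sum_{\bar y\in X}\exp\Big(-A\sum_{0\le j\le J}N_j(\bar y,S)\Big)\le1$$
for every $X\subset S$ of diameter $\le2^J$. This is trivial for $J=-1$, and we use induction on $J$. If the diameter is $\le2^{J-1}$, the induction hypothesis applies. Otherwise $N_J=1$ on $X$, and we split $X$ into at most $e^A$ parts. This proves (10).

Next we attach to each $y\in S$ an exposed $y'\in S$. Put $\mu_j=\frac14+2^{-j-2}$, and let $j\ge1$ be the first index with $d_{\mu_j}(y,S)\le\exp3^j$. Let $\mu^*=(\mu_j+\mu_{j-1})/2$, and let $y'$ maximize $\phi_{\mu^*}(y'-y)$ over $S$. Then $|y-y'|\le2^{j+3}\exp3^j$.

By superadditivity, $d_\mu(y',S)=0$ for $\mu\ge\mu^*$, and $d_\mu(y',S)\le d_\mu(y,S)$ for $\mu\le\mu^*$. If $j\ge2$, the interval $[\mu^*,\mu_{j-1}]$ gives
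$$F(y,S)-F(y',S)\ge2^{-j-3}(9^{j-1}-1).$$
This grows faster than $3^j$. Hence $W_y(S)/W_{y'}(S)$ decreases faster than any power of $|y-y'|$.

Call $y\in S$ *$r$-crowded* if it is not exposed, or is within $r$ of another point of $S$. In that case $y'$ is within $r+|y-y'|$ of another point of $S$. Summing (10) over the possible values of $y-y'$, we obtain
$$\sum_S\ \sum_{y\in S,\ r\text{-crowded}}W_y(S)^2\|u_S\|^2\le(2+r)^C\mathcal D(u).\tag{11}$$

Finally fix $\Lambda=\Lambda(x,r)$ and the part $S'$ of the support outside $\Lambda$. By (7) we may treat the weights as constant. The component with no point in $\Lambda$ is annihilated by $1-P_{x,r}$. The components with two or more points in $\Lambda$ are controlled by (11). For the components with one point $y\in\Lambda$ there are two cases.

If $S'$ is not free at some point of $\Lambda$, there is $y''\in S'$ with $\phi_{1/2}(y''-y)\ge|y''-y|/2-Cr$. Then each $y\in\Lambda$ is $Cr$-crowded in $S'\cup\{y\}$, and (11) applies again.

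Otherwise, the second inequality of Lemma 1, together with (11), controls the part of $\varphi_{S'}(y)$ orthogonal to $h$. The deviation of $\varphi_{S'}$ from a constant on each component of $\Lambda$ is controlled by (9) and the discrete Poincaré inequality. What is left lies in the range of $P_{x,r}$. On summing over $x$, each term is used at most $Cr^\nu$ times. ∎

**Lemma 8.**

*Let $\|O_p\|\le\vartheta$. Suppose that for $r\ge r_0$ both $\|O_pP_{x,r}\|$ and ${\rm dist}(O_p,\mathcal B_{\Lambda(x,r)})$ are $\le\vartheta e^{-\sqrt r}$. Then*
$$\sum_p\|W_xO_pu\|^2\le\vartheta^2[r_0]^C\mathcal D(u).$$

Multiply the best approximation of $O_p$ in $\mathcal B_{\Lambda(x,r)}$ on the right by $1-P_{x,r}$, and call the result $O_{p,r}$. Then $\|O_p-O_{p,r}\|\le2\vartheta e^{-\sqrt r}$. The difference $O_{p,r}-O_{p,r-1}$ belongs to $\mathcal B_{\Lambda(x,r)}$ and vanishes on the range of $P_{x,r}$. Apply (7) and Lemma 7 to each term of the telescoping series. ∎

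**Proposition.**

*There are bounded operators $\mathbf G_\pm:\mathcal K\to\oplus_p\mathcal K$ such that*
$$\mathcal D(u)\le8\big(\|\mathbf G_+u\|^2+\|\mathbf G_-u\|^2\big)\le C'\mathcal D(u),\tag{12}$$
$$\|\mathbf G_\pm u\|^2\le C'\sum_x\|Q_{x,t}(\pm t)u\|^2+C't^{-4}\mathcal D(u)\qquad(t\ge T_3).\tag{13}$$
*Furthermore*
$$\int_{-\infty}^\infty\mathcal D(U(t)u)\,dt\le C'\|u\|^2 .\tag{14}$$

For each $p$ put $G_1^\pm=\Xi_p^\pm$ and $G_k^\pm=Q_{x,T_k}(\pm T_k)G_{k-1}^\pm$. Let $\vartheta_k=\eta^{1.9^k/10}$. We claim that
$$\|(1-Q_{x,t}(\pm t))G_k^\pm\chi_{x,k}\|\le\vartheta_k\tag{15}$$
for $k=1$, $t=T_2$, and for $k\ge2$, $T_{k+1}\le t<T_{k+2}$.

The first case is (C2). In the second, (2) shows that $G_{k-1}^\pm$ is within $\eta^{-1.3}e^{-T_{k-1}}$ of $\mathcal B_{\Lambda(x,4\epsilon T_k)}$, because $k_0$ is large. Up to this error it maps the range of $\chi_{x,k}$ into that of the projection $E$ in Lemma 6, and that lemma gives (15).

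In particular $G_k^\pm\chi_x$ converges in norm, and we define
$$\mathbf G_\pm u=\big(\lim_kW_x\chi_xG_k^{\pm*}u\big)_p .$$
By (2), (4) and (15), Lemma 8 applies with $\vartheta=2\vartheta_k$ and $r_0=CT_{k+2}$ to the operators
$$\chi_{x,k}G_k^{\pm*}(1-Q_{x,t}(\pm t))\quad(k\ge2),\qquad\chi_{x,1}(D_p-G_2^{+*}-G_2^{-*})\quad(k=1).$$
For the last one we use $D_pP_{x,r}=0$. For $t=T_{k+1}$ the first one is $\chi_{x,k}(G_k^\pm-G_{k+1}^\pm)^*$. Lemma 8 also applies to $G_2^{\pm*}$, with $\vartheta=\eta^{-1.3}$.

Since $\log T_k\le\log T_0+Ck\log(k+2)$, the sum $\sum_k\vartheta_k[CT_{k+2}]^C$ tends to $0$ as $T_0\to\infty$. Telescoping gives
$$\mathcal D(u)^{1/2}\le\|\mathbf G_+u\|+\|\mathbf G_-u\|+\tfrac12\mathcal D(u)^{1/2},$$
and also the upper bound in (12).

For (13), choose $k$ with $T_{k+1}\le t<T_{k+2}$, and replace the limit defining $\mathbf G_\pm$ by $W_x\chi_xG_k^{\pm*}Q_{x,t}(\pm t)$. The error is at most $\sum_{l\ge k}\vartheta_l[CT_{l+2}]^C\mathcal D(u)^{1/2}\le C't^{-2}\mathcal D(u)^{1/2}$.

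By (8) and (12), $\mathbf G_\pm^*$ is the product of $W_*$ and a bounded operator. Moreover
$$\sum_xQ_{x,t}W_*^2\le Ct^\nu\sup_{n\ge2^k}n^2e^{-\ell(n)}\le C't^{-4},$$
because $\ell(2^k)$ is of order $k^2$ while $\log t\le C'k\log k$. Thus (13) gives $\|\mathbf G_\pm U(\mp t)\mathbf G_\pm^*\|\le C'(1+|t|)^{-2}$ for $t\ge0$, and for all $t$ by taking adjoints. It follows that
$$\Big\|\int U(-t)\mathbf G_\pm^*\varphi(t)\,dt\Big\|^2\le C'\int\|\varphi(t)\|^2dt .$$
The dual inequality and (12) give (14). ∎

**Conductivity and entropy production.**

Call $A\in\mathcal A$ *almost local* if its distance to $\mathcal A_{\Lambda(0,r)}$ decreases exponentially in $r$. For a real function $f$ on $L$, the rate of change of $H(f)=\sum_xf(x)H_x$ is
$$J(f)=\frac i2\sum_{x,y}(f(y)-f(x))[H_x,H_y].$$

On the crystal, with $\Phi$ invariant under the translations $\tau_x$, the energy current is $j=\frac i2\sum_yy\,[H_0,H_y]$. Put
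$$\langle\!\langle A,B\rangle\!\rangle=\sum_x\big(\omega(A^*\tau_xB)-\omega(A^*)\omega(B)\big).$$
The Green–Kubo formula gives the thermal conductivity in the direction of a unit vector $\xi$ as the limit of $\beta^2\kappa_T(\xi)$, where
$$\kappa_T(\xi)=\frac12\int_{-T}^T\Big(1-\frac{|t|}T\Big)\langle\!\langle\xi\cdot j,\alpha^t(\xi\cdot j)\rangle\!\rangle\,dt .$$

On the junction, restricted to a finite volume $\Lambda$, put $G=\beta_1H(1_{L_1})+\beta_2H(1_{L_2})$, and let $\sigma$ be the state with density proportional to $e^{-G}$. The mean rate of entropy production up to time $T$ is $T^{-1}\sigma(\alpha_\Lambda^TG-G)$. This is the expression shown to be nonnegative in [17], except that we share the energy of the contact between the two reservoirs. Taking $\beta_2=\beta$, we define
$$e_T^{(2)}=\lim_{\Lambda\to L}\ \lim_{\beta_1\to\beta}\ \frac{\sigma(\alpha_\Lambda^TG-G)}{T(\beta_1-\beta_2)^2} .$$

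**Theorem.**

*Let $\nu\ge3$, and let $\Phi^0$ be the finite range interaction* (1), *with parameters chosen as above. There are $\varepsilon_0,\beta_0>0$ such that the following holds whenever $\|\Phi-\Phi^0\|_1<\varepsilon_0$ and $0\le\beta<\beta_0$.*

*(a) For each almost local $A$, the function $\omega(A^*\alpha^tA)-|\omega(A)|^2$ is the Fourier transform of a measure with bounded density. In particular $\omega(A\,\alpha^tB)\to\omega(A)\omega(B)$ as $|t|\to\infty$, for all $A,B\in\mathcal A$.*

*(b) On the crystal, let $\Phi$ be translation invariant. If $A$ is almost local and $\langle\!\langle H_0,A\rangle\!\rangle=0$, then $\langle\!\langle A,\alpha^tA\rangle\!\rangle$ is also the Fourier transform of a measure with bounded density. Moreover, for each unit vector $\xi$,*
$$0<\liminf_{T\to\infty}\kappa_T(\xi)\le\limsup_{T\to\infty}\kappa_T(\xi)<\infty .$$

*(c) On the junction,*
$$0<\liminf_{T\to\infty}e_T^{(2)}\le\limsup_{T\to\infty}e_T^{(2)}<\infty .$$

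For $u\in\mathcal K$ put $\bar u(y)=(e_y,u)/c_y$. Let $\nabla$ be the gradient along bonds. The term $S=\emptyset$ of (9) gives $\|\nabla\bar u\|^2\le C\mathcal D(u)$, and by transience $|\bar u(y)|^2\le C\mathcal D(u)$. With Lemma 7 this yields
$$\sum_{\emptyset\ne S\subset\Lambda(0,r)}\|u_S\|^2\le[r]^C\mathcal D(u).$$
The vector $\hat A$ is orthogonal to $\Omega$ and exponentially localized, so $|(\hat A,u)|^2\le C'\mathcal D(u)$. By (14), $\int|(\hat A,U(t)u)|^2dt\le C'\|u\|^2$ for all $u$. By Plancherel's theorem the spectral measure of $\hat A$ has a density $\le C'/2\pi$. This proves (a).

In case (b), the vector $\widehat{\tau_xA}$ is orthogonal to both $\Omega$ and $e(1)$. Truncate it to $\Lambda(x,r)$ and apply $1-P_{x,r}$. The resulting vectors converge to it exponentially fast in $r$. Telescoping and Lemma 7 give
$$\sum_x|(\widehat{\tau_xA},u)|^2\le C'\mathcal D(u).$$
The spectral density of $\sum_{x\in\Lambda}\widehat{\tau_xA}$ is thus $\le C'|\Lambda|$. We divide by $|\Lambda|$ and let the cube $\Lambda$ grow to obtain the first assertion.

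This assertion applies to $\xi\cdot j$. Indeed, in a finite cube the total current is $i[H_\Lambda,\sum_xxH_x]$, which is uncorrelated with $H_\Lambda$, and Lemma 2(a) then gives $\langle\!\langle H_0,j\rangle\!\rangle=0$. The upper bound on $\kappa_T$ follows, since $\kappa_T$ is a Fejér mean of the spectral density.

For (c), put $J=J(1_{L_1})$ and $\Delta=\int_0^T\alpha^tJ\,dt$. In finite volume, first order perturbation theory and stationarity show that the inner limit defining $e_T^{(2)}$ is $(\Delta,\Delta)/2T$, where $(\cdot,\cdot)$ is the Duhamel two-point function. If $\mu$ is the spectral measure of $\hat J$, we obtain
$$e_T^{(2)}=\frac1{2T}\int\frac{4\sin^2(ET/2)}{E^2}\,\frac{\tanh(\beta E/2)}{\beta E/2}\,d\mu(E)=\frac{\|\hat\Delta\|^2}{2T}+O(1/T).$$
The upper bound follows from (a).

We prove the two lower bounds together. Let $f$ be bounded, with $\nabla f$ of finite support. Let $\pi_y$ project on the sets $S$ whose lexicographically first point is $y$. By Lemma 2(c),
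$$\sum_xf(x)\hat H_x-\|h\|_2\,e(f)=\sum_{x,y}(f(x)-f(y))\pi_y\hat H_x .$$
This has norm $\le C'\|\nabla f\|$, because $\|\pi_y\hat H_x\|$ decreases exponentially with the graph distance. Similarly $\|\widehat{J(f)}\|\le C'\|\nabla f\|$. Therefore $u(t):=U(t)e(f)=e(f)+A_t$, where $A_t\in\mathcal K$ and
$$\Big\|\,\|h\|_2A_t-\int_0^tU(s)\widehat{J(f)}\,ds\Big\|\le C'\|\nabla f\| .\tag{16}$$

The inequalities (9), (12), (13) remain valid on $e(f)+\mathcal K$, even if $f$ is not square summable. Indeed, the proof of Lemma 7 used the summability of $\varphi_S$ only for $S\ne\emptyset$. The operators to which Lemma 8 was applied annihilate $\Omega$ and are exponentially localized, so they act on $e(f)$ term by term. For the same reason $Q_{x,t}(\pm t)u(\mp t)=U(\mp t)Q_{x,t}e(f)$, and this vanishes because $Q_{x,t}$ requires two points.

Since $\mathcal D(u(t))\le C'(1+t^2)\|\nabla f\|^2$, (13) gives
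$$\|\mathbf G_\pm u(\mp t)\|\le C'\|\nabla f\|/t\qquad(t\ge T_3).$$
Now let $T/3\le t\le2T/3$. We use this bound directly for $\mathbf G_-u(t)$. For $\mathbf G_+u(t)$ we write $u(t)=u(t-T)+U(t-T)A_T$, and use the same bound for the first term and (14) for the second. With (9) and (12) we find
$$\int_{T/3}^{2T/3}\|\nabla(f+\bar A_t)\|^2dt\le C'\|A_T\|^2+C'\|\nabla f\|^2/T .\tag{17}$$

On the junction take $f=1_{L_1}$. The function $f+\bar A_t$ tends to $1$ at infinity in $L_1$ and to $0$ in $L_2$. By transience, and because the contact is a bond, the integrand in (17) is bounded below by a positive constant. Hence $\|A_T\|^2\ge T/C'$ for large $T$, and (16) proves (c).

On the crystal take $f(x)=f_0(x/l^2)\cos(\xi\cdot x/l)$, with $f_0$ smooth of compact support, and let $l\to\infty$ at fixed $T$. We have
$$\|\nabla(f+\bar A_t)\|^2\ge\|\nabla f\|^2-2\|\nabla^*\nabla f\|\,\|\bar A_t\| ,$$
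where $\|\bar A_t\|\le C'T\|\nabla f\|$ and $\|\nabla^*\nabla f\|/\|\nabla f\|\to0$. Also, by Taylor's formula and exponential clustering,
$$\|\nabla f\|^{-2}\Big\|\int_0^TU(s)\widehat{J(f)}\,ds\Big\|^2\to2T\kappa_T(\xi).$$
Thus (16) and (17) give $T/3\le C'T\kappa_T(\xi)+C'$, which completes the proof. ∎

**Remark.**

By (b), the multiples of the energy are the only time invariant vectors in the Hilbert space defined by $\langle\!\langle\cdot,\cdot\rangle\!\rangle$. Our systems are thus nonintegrable in a strong sense.

Parts (a) and (c) do not require translation invariance. The two reservoirs may have slightly different interactions, and may be weakly disordered.

**The nonlinear problem.**

In (c) the temperature difference tends to $0$ before $T$ tends to infinity. To prove $e_\rho>0$ for the steady states of [17] at fixed $\beta_1\ne\beta_2$, one must exchange these limits. Our method follows only fronts which have empty space ahead of them. The nonlinear problem seems to require control of fronts born inside a cloud of diffusing energy, and so does the convergence of $\kappa_T$. Both remain open for the present systems.

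**Appendix: the automorphism $\gamma$.**

We prove Lemma 2. Consider interactions with $\Psi(X)\in\mathcal B_X$, and ascribe $[K(X),\Psi(X')]$ to $X\cup X'$. Then, for $\lambda'<\lambda$,
$$\|[K,\Psi]\|_{\lambda'}\le C(\lambda-\lambda')^{-1}\|K\|_\lambda\|\Psi\|_\lambda .$$

We use the abstract Cauchy–Kowalewski theorem [14] in the following form. Suppose that, in a scale of Banach spaces, $\mathcal F(0)=0$ and
$$\|\mathcal F(u)-\mathcal F(u')\|_{\lambda'}\le B(\lambda-\lambda')^{-1}\|u-u'\|_\lambda$$
on the balls of radius $2\rho$. If $\|u(0)\|_\lambda\le\rho$, then $\dot u=\mathcal F(u)$ has a solution with $\|u(s)\|_{\lambda/2}\le2\rho$ for $|s|\le\lambda/(CB)$.

Given $\Psi$, write $\psi_X=(1-E_X)\Psi(X)\Omega$. The rank one operators below act on the factors in $X$. First solve
$$\dot\Psi=[K,\Psi],\qquad K(X)=\tfrac12\big(|\psi_X\rangle\langle\Omega|-|\Omega\rangle\langle\psi_X|\big),\qquad\Psi(0)=\Phi/\|h\|_2 ,$$
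up to the time $s=\beta\|h\|_2=o(1)$. This is possible since $\|\Psi(0)\|_1\le C$.

The solution on $X$ depends only on the data on subsets of $X$. Its restriction to a finite $\Lambda$ thus solves the same equation. Let $\dot{\mathcal V}=K_\Lambda\mathcal V$ with $\mathcal V(0)=1$, where the index $\Lambda$ denotes the sum over $X\subset\Lambda$. Then $\Psi_\Lambda(s)=\mathcal V\Psi_\Lambda(0)\mathcal V^*$, and the unit vector $\Omega_s=\mathcal V^*\Omega$ satisfies
$$\dot\Omega_s=-\tfrac12\big(\Psi_\Lambda(0)-(\Omega_s,\Psi_\Lambda(0)\Omega_s)\big)\Omega_s .$$
At the final time $\Omega_s$ is therefore proportional to $e^{-\beta H_\Lambda/2}$.

By the Lieb–Robinson bound, $\mathcal V\cdot\mathcal V^*$ is quasilocal uniformly in $\Lambda$, and converges to an automorphism $\gamma_1$. This gives (a) for $\gamma_1$. The vector $e^{-\beta H_\Lambda/2}$ is annihilated by ${\rm ad}H_\Lambda$, so the state $(\Omega,\gamma_1(\cdot)\Omega)$ on $\mathcal B$ is invariant, and (b) follows for $\gamma_1$.

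At the final time, $\Psi$ is the sum of the one-site interaction $h_x/\|h\|_2$ and of a remainder with $\|\cdot\|_{1/4}\le\rho=o(1)$. We take this remainder as the initial value of a second flow. Choose a point $x=x(X)$ in each $X$, and let $\psi_X^\perp$ be the part of $\psi_X$ orthogonal to all $e_y$. Solve
$$\dot\Psi=[K,\Psi],\qquad\dot c_y=\sum_{X\ni y}(e_y,\psi_X),\qquad c_y(0)=1,$$
$$K(X)=\bar c_x^{-1}|e_x\rangle\langle\psi_X^\perp|-c_x^{-1}|\psi_X^\perp\rangle\langle e_x| .$$
With the norms $\|\Psi\|_\lambda+\sqrt\rho\,\sup_y|c_y-1|$, the constant $B$ is $O(\sqrt\rho)$. The solution therefore exists up to $s=1$, with $\|K\|_{1/8}=o(1)$ and $c_y=1+o(1)$.

Since $K(X)\Omega=0$, this flow is implemented by unitaries $\mathcal V(s)$ which fix $\Omega$. We have $\sum_XK(X)\sum_yc_ye_y=-\sum_X\psi_X^\perp$. Hence, in each $\mathcal K(S)$,
$$\frac d{ds}\,\mathcal V^*\sum_yc_ye_y=\mathcal V^*\sum_X\psi_X(s)=\sum_X\psi_X(0).$$
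Thus $\mathcal V(1)$ maps $\sum_ye_y+\sum_X\psi_X(0)$ to $\sum_yc_y(1)e_y$. The automorphism $\gamma=\mathcal V(1)\gamma_1(\cdot)\mathcal V(1)^*$ retains (a) and (b), and satisfies (c). ∎

**References.**

[1] D. Ampelogiannis and B. Doyon. "Rigorous bound on hydrodynamic diffusion for chaotic open spin chains." arXiv:2501.07749.

[2] W.H. Aschbacher and C.-A. Pillet. "Non-equilibrium steady states of the XY chain." J. Statist. Phys. **112**, 1153-1175 (2003).

[3] F. Bonetto, J.L. Lebowitz, and L. Rey-Bellet. "Fourier's law: a challenge to theorists." In *Mathematical Physics 2000*, 128-150. Imperial College Press, London, 2000.

[4] B. Doyon. "Lower bounds for ballistic current and noise in non-equilibrium quantum steady states." Nucl. Phys. B **892**, 190-210 (2015).

[5] V. Enss. "Asymptotic completeness for quantum mechanical potential scattering. I." Commun. Math. Phys. **61**, 285-291 (1978).

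[6] J. Fröhlich, M. Merkli, and D. Ueltschi. "Dissipative transport: thermal contacts and tunnelling junctions." Ann. Henri Poincaré **4**, 897-945 (2003).

[7] J. Fröhlich and T. Spencer. "Absence of diffusion in the Anderson tight binding model for large disorder or low energy." Commun. Math. Phys. **88**, 151-184 (1983).

[8] P. Gács. "Reliable computation with cellular automata." J. Comput. System Sci. **32**, 15-78 (1986).

[9] V. Jakšić and C.-A. Pillet. "Non-equilibrium steady states of finite quantum systems coupled to thermal reservoirs." Commun. Math. Phys. **226**, 131-162 (2002).

[10] T. Kato. "Wave operators and similarity for some non-selfadjoint operators." Math. Ann. **162**, 258-279 (1966).

[11] V. Khemani, A. Vishwanath, and D.A. Huse. "Operator spreading and the emergence of dissipative hydrodynamics under unitary evolution with conservation laws." Phys. Rev. X **8**, 031057 (2018). See also T. Rakovszky, F. Pollmann, and C.W. von Keyserlingk, *ibid.* **8**, 031058 (2018).

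[12] M. Michel, G. Mahler, and J. Gemmer. "Fourier's law from Schrödinger dynamics." Phys. Rev. Lett. **95**, 180602 (2005).

[13] B. Nachtergaele, R. Sims, and A. Young. "Quasi-locality bounds for quantum lattice systems. I." J. Math. Phys. **60**, 061101 (2019).

[14] T. Nishida. "A note on a theorem of Nirenberg." J. Differential Geom. **12**, 629-633 (1977).

[15] T. Prosen. "Lower bounds on high-temperature diffusion constants from quadratically extensive almost-conserved operators." Phys. Rev. E **89**, 012142 (2014).

[16] D. Ruelle. "Natural nonequilibrium states in quantum statistical mechanics." J. Statist. Phys. **98**, 57-75 (2000).

[17] D. Ruelle. "Entropy production in quantum spin systems." Commun. Math. Phys. **224**, 3-16 (2001).

[18] N. Shiraishi. "Proof of the absence of local conserved quantities in the XYZ chain with a magnetic field." Europhys. Lett. **128**, 17002 (2019).

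[19] T.-H. Yang, E. Jeon, S. Gopalakrishnan, and D.A. Abanin. "Simple slow operators and quantum thermalization." arXiv:2604.13172.
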